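\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}_K}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\title[Classic universal forms of bounded rank]{On classic universal quadratic forms of bounded rank over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r$ be a positive integer. We prove that only finitely many totally real number fields with units of all signatures, of all degrees together, admit a classic universal quadratic lattice of rank $r$. With no assumption on units, we prove that the totally real fields admitting a universal diagonal form in $r$ variables have bounded degree. When the root discriminant is bounded, the number of variables of such a form grows at least exponentially with the degree.
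\end{abstract}
\maketitle

\section{Introduction}

Siegel \cite{Si} showed that $\Q$ and $\Q(\sqrt5)$ are the only totally real fields in which every totally positive integer is a sum of integral squares. Every totally real field nevertheless has a universal quadratic form \cite{HKK}, and the main question is how many variables it needs (see the survey \cite{Ka}). Locally a bounded number suffices. He \cite{He} classified the classic $n$-universal lattices over all dyadic local fields for $n\ge2$, and used the classification to exclude certain lattices of rank $n+3$ over number fields. An obstruction to every lattice of a given large rank has to be global.

For rank three, Kitaoka conjectured that only finitely many totally real fields have a classic universal form. Kala, Kominers, Oller and Yatsyna \cite{KKOY} recently proved this: the only such fields are the three quadratic fields of \cite{CKR}. For arbitrary rank, the known results concern fields of a fixed degree or special families. The minimal rank is large for most real quadratic fields \cite{BK,KYZ}, and it is unbounded in each degree at least two \cite{Ya2}. For fields with units of all signatures there are lower bounds in the monogenic primitive case \cite{Ya1} and in the cubic case \cite{Ol}. We know of no earlier result that bounds the degree in terms of an arbitrary rank, even for diagonal forms.

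In this paper we obtain such bounds. We extend the finiteness statement in Kitaoka's conjecture to every rank for fields with units of all signatures (Theorem \ref{thm:main}), and we bound the degree for diagonal forms over all totally real fields (Theorem \ref{thm:diag}).

Let $K$ be a totally real number field of degree $d$ and discriminant $\Delta$. Its \textit{root discriminant} is $\Delta^{1/d}$. We write $\OO$ for the ring of integers, $\OO^+$ for the set of totally positive integers, $U$ for the unit group, and $U^+=U\cap\OO^+$. The signatures of units form a subgroup of index $[U^+:U^2]$ in $\{\pm1\}^d$. Thus $K$ has units of all signatures if and only if $U^+=U^2$, or equivalently, its class number equals its narrow class number. An element of $\OO^+$ is \textit{indecomposable} if it is not a sum of two elements of $\OO^+$.

An $\OO$-lattice $L$ is a finitely generated $\OO$-module, not necessarily free, in a totally positive definite quadratic space over $K$ with bilinear form $B$ and $Q(v)=B(v,v)$. It is \textit{classic integral} if $B(L,L)\subseteq\OO$, and \textit{classic universal} if moreover $Q(L)\supseteq\OO^+$.

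\begin{thm}\label{thm:main}
Let $r$ be a positive integer. Only finitely many totally real number fields with units of all signatures admit a classic universal lattice of rank at most $r$.
\end{thm}

For diagonal forms no condition on the units is needed to bound the degree.

\begin{thm}\label{thm:diag}
For every positive integer $r$ there is a constant $d(r)$ with the following property. If a totally real number field $K$ admits a universal diagonal form in $r$ variables, or more generally a classic universal orthogonal sum of $r$ lattices of rank one, then $[K:\Q]\le d(r)$.
\end{thm}

\begin{re}
\begin{enumerate}
\item[(i)] Theorem \ref{thm:main} is false without the condition on units, and Theorem \ref{thm:diag} cannot be strengthened to a finiteness statement: infinitely many real quadratic fields have a universal diagonal form in eight variables \cite{Kim}.
\item[(ii)] A positive definite classic $n$-universal lattice in the sense of \cite{He} is classic universal. So both theorems hold for such lattices, for every $n\ge1$.
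\item[(iii)] For ternary lattices that are not free, \cite{KKOY} settles Kitaoka's conjecture when $U^+\ne U^2$. Theorem \ref{thm:main} gives finiteness in the other case.
\item[(iv)] We do not bound the degree for non-diagonal lattices when $U^+\neq U^2$, or for lattices that are not classic integral. Our bounds are not explicit.
\end{enumerate}
\end{re}

Siegel's theorem says that the indecomposables lie in a single square class only for $\Q$ and $\Q(\sqrt5)$. Theorem \ref{thm:diag} rests on the following quantitative counterpart.

\begin{thm}\label{thm:indec}
For every $\delta>1$ there are $c>0$ and $d_0$ such that, in every totally real field of degree $d\ge d_0$ and root discriminant at most $\delta$, the indecomposables meet at least $e^{cd}$ classes of $K^\times/K^{\times2}$. In particular, every universal diagonal form over such a field has at least $e^{cd}$ variables.
\end{thm}

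\begin{ex}
The root discriminant is constant in an infinite unramified tower of totally real fields, such as the one in \cite{Ma}. So Theorem \ref{thm:indec} applies to its layers. Since indecomposables have norm at most $\Delta$ \cite{KY}, they meet at most $2^d\zeta(2)^d\Delta^2$ square classes. Hence the exponential order of growth is correct.
\end{ex}

The proof of Theorem \ref{thm:main} is a descent. After reducing to bounded root discriminant, we consider the infimum of the numbers $x$ for which exponentially many principal ideals have norm at most $x^d$. We represent totally positive generators of these ideals by vectors of $L$. Inner products of independent vectors then have norm at most $(x^2-1)^{d/2}$ in absolute value. The main point (Proposition \ref{prop:ideals}) is that they again generate exponentially many ideals. We prove this by a form of the determinant method of Bombieri and Pila \cite{BP} in which the height is bounded and the degree of the field grows.

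Section \ref{sec:pre} contains preliminary lemmas. In Section \ref{sec:rd} we bound the root discriminant, and in Section \ref{sec:ideals} we study the ideals generated by inner products. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:diag} and \ref{thm:indec} in Section \ref{sec:diag}.

\section{Preliminaries}\label{sec:pre}

From now on all $\OO$-lattices are classic integral, and ``universal'' means ``classic universal''. The letters $\sigma,\tau$ denote real places of $K$. We write $\alpha_\sigma$ for the conjugates of $\alpha\in K$ and regard $K$ as a subset of $\R^d$. For $v\in KL$, its image $v_\sigma$ in the Euclidean space $KL\otimes_\sigma\R$ satisfies $|v_\sigma|^2=Q(v)_\sigma$. Let $\mathfrak d^{-1}$ be the codifferent, and put
\[
g=\frac{\log\Delta}{2d},\qquad \mu=\min_{0\ne y\in\mathfrak d^{-1}}|\N(y)|^{1/d}.
\]
Then $e^{-2g}\le\mu\le1$. The first lemma is standard.

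\begin{lem}\label{lem:basic}
Let $L$ be an $\OO$-lattice of rank at most $r$.
\begin{enumerate}
\item[\rm(i)] If $v,w\in L$ are linearly independent, then
\[
|\N(B(v,w))|^{2/d}\le \N(Q(v)Q(w))^{1/d}-1.
\]
\item[\rm(ii)] If $L$ is universal, there is a set $J$ of fewer than $r$ places such that every choice of signs outside $J$ is attained by a unit.
\end{enumerate}
\end{lem}

\begin{proof}
The element $Q(v)Q(w)-B(v,w)^2$ lies in $\OO^+$, and the geometric mean is superadditive. This gives (i). By (i), vectors representing units in different classes of $U^+/U^2$ are orthogonal, so $[U^+:U^2]\le r$. A subspace of codimension $j$ in $\mathbb F_2^d$ projects onto some $d-j$ coordinates, which gives (ii).
\end{proof}

A \textit{box} in $\R^d$ is a product of open intervals. If their lengths are $t_\sigma$, its \textit{level} is $\frac1d\sum_\sigma\log t_\sigma$.

\begin{lem}\label{lem:box}
There is an absolute integer constant $A\ge6$ such that every box of level $s\ge\log(A/\mu)$ contains at least $A^{-d}e^{(s-g)d}$ and at most $A^de^{(s-g)d}$ elements of $\OO$.
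\end{lem}

\begin{proof}
Fix a smooth function $f$ supported in $(0,1)$ with $0\le f\le3$, $\int f=1$ and $f\ge1$ on $[\frac13,\frac23]$. Then $|\hat f(\xi)|\le C(1+|\xi|)^{-3}$ for some $C$. For the box $\prod_\sigma(a_\sigma,a_\sigma+t_\sigma)$, Poisson summation gives
\[
\sum_{\alpha\in\OO}\prod_\sigma f\Big(\frac{\alpha_\sigma-a_\sigma}{t_\sigma}\Big)=e^{(s-g)d}(1+E),\qquad |E|\le\sum_{0\ne y\in\mathfrak d^{-1}}\prod_\sigma|\hat f(t_\sigma y_\sigma)|.
\]
For $y\ne0$ we have $\prod_\sigma|t_\sigma y_\sigma|\ge A^d$. Applying this to differences, we see that a unit cube contains at most one of the points $(t_\sigma y_\sigma)_\sigma$. Hence
\[
|E|\le (C/A)^d\sum_{y\ne0}\prod_\sigma(1+|t_\sigma y_\sigma|)^{-2}\le(2\zeta(2)C/A)^d\le\tfrac12
\]
for $A\ge8C$. The lower bound follows. For the upper bound, use the concentric box with sides $3t_\sigma$.
\end{proof}

Let $\Lambda$ be a full lattice in a real vector space and $M$ a positive definite quadratic form on that space. Put $\Theta(M)=\sum_{x\in\Lambda}e^{-M(x)/2}$. The \textit{Gaussian vector} of $(\Lambda,M)$ is the random vector equal to $x\in\Lambda$ with probability $e^{-M(x)/2}/\Theta(M)$. Part (i) of the next lemma is essentially due to Regev and Stephens-Davidowitz \cite{RS1}, and (ii) is well known.

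\begin{lem}\label{lem:gauss}
Let $x$ be the Gaussian vector of $(\Lambda,M)$, and let $P,P'$ be positive semidefinite quadratic forms.
\begin{enumerate}
\item[\rm(i)] We have $\operatorname{Cov}(P(x),P'(x))\ge0$ and
\[
\Theta(M+P+P')\,\Theta(M)\ge\Theta(M+P)\,\Theta(M+P').
\]
\item[\rm(ii)] If $\xi$ is a linear form of norm $\|\xi\|$ with respect to $M$, then $\E e^{\xi(x)}\le e^{\|\xi\|^2/2}$ and $\E\cos\xi(x)>0$.
\item[\rm(iii)] Let $z$ be the sum of $j$ independent copies of $x$. If $M'$ is positive definite, $M'\le M/j$ and $P\le P'$, then
\[
\frac{\Theta(M'+P)}{\Theta(M'+P')}\ge\frac{\E e^{-P(z)/2}}{\E e^{-P'(z)/2}}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $a,b$ be linear forms and $y$ an independent copy of $x$. The pair $(x+y,x-y)$ runs over all pairs that are congruent modulo $2\Lambda$. Therefore
\begin{align*}
2\operatorname{Cov}(a(x)^2,b(x)^2)&=\E\big[a(x+y)b(x+y)\,a(x-y)b(x-y)\big]\\
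&=\Theta(M)^{-2}\sum_{c\in\Lambda/2\Lambda}\Big(\sum_{z\in c}a(z)b(z)e^{-M(z)/4}\Big)^2\ge0.
\end{align*}
This proves the first assertion. It shows that $\partial_s\partial_t\log\Theta(M+sP+tP')\ge0$, and integration gives the second.

(ii) Completing the square shows that $e^{-\|\xi\|^2/2}\Theta(M)\E e^{\xi(x)}$ is the Gaussian sum over a translate of $\Lambda$. By Poisson summation this is at most $\Theta(M)$. Poisson summation also expresses $\E\cos\xi(x)$ as a positive multiple of a Gaussian sum over a translate of the dual lattice.

(iii) By (i), on any lattice the ratio $\Theta(M+P)/\Theta(M+P')$ does not increase when $M$ increases. Apply this on $\Lambda^j$, with $z=x_1+\dots+x_j$, to $P(z)$, $P'(z)$ and the forms
\[
(1-\eta)M'(z)+\eta\sum_{i\ge2}M(x_i)\ \le\ \sum_{i\ge1}M(x_i)\qquad(0<\eta<1).
\]
For the form on the left, the sums factor in the coordinates $z,x_2,\dots,x_j$. Now let $\eta\to0$.
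\end{proof}

\section{Bounds for the root discriminant}\label{sec:rd}

Throughout this section $L$ is a universal $\OO$-lattice of rank at most $r$. Implied constants depend only on $r$ unless indicated. The first lemma combines the trace forms of \cite{Ya1} with the polynomial method for sets with few distances (cf. \cite{LRS,RS2}).

\begin{lem}\label{lem:mu}
For any $J$ as in Lemma \ref{lem:basic}(ii), we have
\[
\log(1/\mu)\le g+r|J|g/d+O(1).
\]
\end{lem}

\begin{proof}
Take $y\in\mathfrak d^{-1}$ with $|\N(y)|=\mu^d$. After multiplying by a unit, $y_\sigma>0$ for $\sigma\notin J$. By Lemma \ref{lem:box}, at least $(\mu e^g)^{-d}$ integers $\alpha$ satisfy $0<\alpha_\sigma<A/|y_\sigma|$ for all $\sigma$. So at least as many $v\in L$ satisfy $|y_\sigma|Q(v)_\sigma<A$ for all $\sigma$.

A ball of radius $\sqrt A$ in $\R^r$ can be cut into $O(\mu^{-r/2})=O(e^{rg})$ parts of squared diameter less than $\mu/r$. Doing this at each $\sigma\in J$, we find a set $S$ of these vectors such that
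\[
|S|\gg(\mu e^g)^{-d}e^{-r|J|g},\qquad |y_\sigma|Q(v-v')_\sigma<\mu/r\quad(v,v'\in S,\ \sigma\in J).
\]
For distinct $v,v'\in S$, the $d$ numbers $|y_\sigma|Q(v-v')_\sigma$ have product at least $\mu^d$. So one of them is at least $\mu$, and its place is not in $J$. With $q=\Tr(yQ)$, it follows that $q(v-v')$ is an integer between $1$ and $4Ad$.

For $v\in S$, the polynomial $x\mapsto\prod_{i=1}^{4Ad}(q(x-v)-i)$ on $L\otimes_{\mathbb Z}\R$ vanishes on $S\setminus\{v\}$ but not at $v$. These polynomials are thus linearly independent. They have degree $8Ad$ in at most $rd$ variables, so $|S|\le2^{(r+8A)d}$.
\end{proof}

\begin{cor}\label{cor:fixed}
If $K$ has units of all signatures, then $\Delta$ is bounded in terms of $r$ and $d$.
\end{cor}

\begin{proof}
We may assume $d\ge2$. The elements of trace zero in $\mathfrak d^{-1}$ form a lattice of rank $d-1$ and covolume at most $\sqrt d\,e^{-gd}$. By Minkowski's theorem, $\log(1/\mu)\ge gd/(d-1)-O_d(1)$. Compare this with Lemma \ref{lem:mu} for $J=\emptyset$.
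\end{proof}

\begin{prop}\label{prop:rd}
There are $d_1$ and $g_1$, depending only on $r$, such that $d\ge d_1$ implies $g\le g_1$.
\end{prop}

For the rest of the section we suppose the contrary. So we have a sequence of pairs $(K,L)$ with $d\to\infty$ and $g\to\infty$. All estimates are meant far along this sequence and are uniform in the other variables. Put $\varepsilon=1/(16r)$. Lemma \ref{lem:mu} gives $\log(1/\mu)\le g+o(g)$. By Lemma \ref{lem:box}, enlarging the box if necessary in the first case,
\begin{align}
&\text{a box of level at most $g+O(1)$ contains at most $e^{o(gd)}$ integers;}\label{eq:few}\\
&\text{a box of level at least $(1+2\varepsilon)g$ contains at least $e^{\varepsilon gd}$ integers.}\label{eq:many}
\end{align}

We use the logarithm of a theta series as a measure of size, as in \cite{GS}. For $D\in\R^d$ and a $K$-subspace $F$ of $KL$, put
\[
M_D(v)=\sum_\sigma e^{-2D_\sigma}Q(v)_\sigma,\qquad h_F(D)=\log\sum_{v\in L\cap F}e^{-M_D(v)/2}.
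\]
Let $\ee_\sigma$ be the standard basis vectors of $\R^d$ and $\one=\sum_\sigma\ee_\sigma$.

\begin{lem}\label{lem:F}
Among the subspaces $F$ maximizing $h_F(D)-\dim F$ there is one, $F(D)$, which contains all the others. If $D\le D'$ coordinatewise, then $F(D)\subseteq F(D')$.
\end{lem}

\begin{proof}
Take a maximizing sequence $F_i$ of constant dimension such that each $v\in L$ lies in almost all or in only finitely many $F_i$. By dominated convergence, the span of the vectors of the first kind is a maximizer.

Let $F_1$ and $F_2$ be maximizers for $D$ and $D'$, respectively. Choose semidefinite forms $P_i$ with kernel $F_i\otimes_\Q\R$. Apply Lemma \ref{lem:gauss}(i) on $L\cap(F_1+F_2)$ with $M=M_{D'}$, $P=tP_2$ and $P'=M_D-M_{D'}+tP_1$. As $t\to\infty$ we obtain
\[
h_{F_1\cap F_2}(D)+h_{F_1+F_2}(D')\ge h_{F_1}(D)+h_{F_2}(D').
\]
Hence $F_1+F_2$ is a maximizer for $D'$. Both assertions follow.
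\end{proof}

Given $D$, write $F=F(D)$, $k=k(D)=\dim F$ and $X_\sigma(v)=e^{-D_\sigma}v_\sigma\in F\otimes_\sigma\R$. Let $X_\sigma$ be the value of this map at the Gaussian vector of $(L\cap F,M_D)$, and let $C_\sigma$ be its covariance matrix. It is positive definite, and $C_\sigma\le I$ by Lemma \ref{lem:gauss}(ii). Denote its eigenvalues by $e^{-2m_{\sigma,i}}$, where $1\le i\le k$ and $m_{\sigma,i}\ge0$, and put
\[
m(D)=\frac1d\sum_{\sigma,i}m_{\sigma,i}.
\]
These quantities are invariant under translating $D$ by $(\log|u_\sigma|)_\sigma$ for $u\in U$. By Dirichlet's unit theorem, the hyperplane $\frac1d\sum_\sigma D_\sigma=s$ modulo these translations is compact. We write $\Av_s$ for the average over it.

The function $\Av_sk$ is nondecreasing in $s$ and takes values in $[0,r]$. So we can fix $s$ with
\[
(\tfrac12+\varepsilon)g\le s\le(\tfrac12+2\varepsilon)g,\qquad \Av_sk-\Av_{s-2g/d}k=O(1/d).
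\]
From now on $D$ lies on this hyperplane. By Lemma \ref{lem:F}, for each $\sigma$ and each $u\in[0,2g]$,
\begin{equation}\label{eq:stable}
F(D-u\ee_\sigma)=F(D)\quad\text{for all but a proportion $O(1/d)$ of the $D$.}
\end{equation}

\begin{lem}\label{lem:upper}
For every $D$ we have
\begin{enumerate}
\item[\rm(i)] $m(D)\le ks-g/2$;
\item[\rm(ii)] $h_F(D+2g\one)\le kd(s+g)+O(d)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:many}, at least $e^{\varepsilon gd}$ integers satisfy $0<\alpha_\sigma<e^{2D_\sigma}$ for all $\sigma$. Each is represented by a vector with $M_D(v)\le d$. Hence
\[
h_F(D)\ge h_{KL}(D)-r\ge\varepsilon gd/2.
\]
Put $Y_\sigma(v)=C_\sigma^{-1/2}X_\sigma(v)$ and
\[
S=\Big\{v\in L\cap F:\ \sum_\sigma|Y_\sigma(v)|^2\le4kd\Big\}.
\]
By Markov's inequality the Gaussian vector lies in $S$ with probability at least $3/4$. No single value has probability more than $e^{-h_F(D)}$, so $|S|\ge\frac34e^{\varepsilon gd/2}$. By the definition of $F(D)$, each proper subspace of $F$ has probability at most $1/e$. Hence $S$ contains a basis $w_1,\dots,w_k$ of $F$.

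(i) For $v\in S$, let $\gamma_i(v)\in\OO$ be the determinant of the matrix obtained from $(B(w_a,w_b))_{a,b}$ by replacing row $i$ with $(B(v,w_b))_b$. By Cramer's rule, $\gamma_1(v),\dots,\gamma_k(v)$ determine $v$. Let $\rho_\sigma$ be the least integer exceeding $|Y_\sigma(v)|^2$ and all $|Y_\sigma(w_a)|^2$. Hadamard's inequality gives
\[
|\gamma_i(v)_\sigma|<e^{2kD_\sigma}\det(C_\sigma)\,\rho_\sigma^k.
\]
Since $\sum_\sigma\rho_\sigma=O(d)$, there are $e^{O(d)}$ possible tuples $(\rho_\sigma)$, and $\prod_\sigma\rho_\sigma=e^{O(d)}$. So $\gamma_i(S)$ is covered by $e^{O(d)}$ boxes of level $2ks-2m(D)+O(1)$. If $2ks-2m(D)\le g$, then \eqref{eq:few} gives $|S|\le e^{o(gd)}$, a contradiction.

(ii) Let $z\in F$ be a nonzero vector in the dual of $L\cap F$ with respect to $\Tr\circ B$. Then $B(z,w_a)$ is a nonzero element of $\mathfrak d^{-1}$ for some $a$, so $\N(Q(z)Q(w_a))\ge e^{-4gd}$. Also $M_D(w_a)\le4kd$, so $\N(Q(w_a))\le(4ke^{2s})^d$. The form dual to $M_{D+2g\one}$ therefore satisfies
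\[
M^*(z)=\sum_\sigma e^{2D_\sigma+4g}Q(z)_\sigma\ge\frac d{4k}.
\]
By packing balls, at most $(1+4\sqrt{kn})^{kd}$ dual vectors have $M^*(z)\le nd$. Thus $\sum_ze^{-2\pi^2M^*(z)}=e^{O(d)}$. Since $L\cap F$ is classic integral, its covolume for $\Tr\circ Q$ is at least $\Delta^{k/2}=e^{kgd}$. Poisson summation now gives $h_F(D+2g\one)\le kd(s+2g)-kgd+O(d)$.
\end{proof}

In the next lemma, $\partial_\sigma h_F$ is the derivative in $D_\sigma$ with $F$ held fixed. By Lemma \ref{lem:gauss}(i) and (ii), it lies in $[0,r]$ and is nondecreasing in $D_\tau$ for $\tau\ne\sigma$.

\begin{lem}\label{lem:growth}
Let $T=\sqrt g$. For every $\sigma$ and every $W\in[0,2g]$,
\[
\Av_s\,\partial_\sigma h_{F(D)}(D+W\one)\ge\Av_s\#\{i:m_{\sigma,i}\le W-2T\}-o(1).
\]
\end{lem}

\begin{proof}
First fix $D$, and write $m_i=m_{\sigma,i}$. Let $Z$ be the sum of $j=\lfloor e^{2W}\rfloor$ independent copies of $X_\sigma$, and put $\varphi(\theta)=\E\cos\langle\theta,X_\sigma\rangle>0$. For $R>0$ we have
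\[
\psi(R):=\E e^{-|Z|^2/2R^2}=(2\pi)^{-k/2}\int_{\R^k}\varphi(\theta/R)^je^{-|\theta|^2/2}\,d\theta.
\]
We claim that
\begin{equation}\label{eq:psi}
\psi(R)\asymp\prod_i\min\{1,Re^{m_i-W}\}\qquad\text{for }R\ge e^T.
\end{equation}
Use orthonormal coordinates in which $C_\sigma$ is diagonal. Then $\varphi(\theta)\ge1-\frac12\sum_ie^{-2m_i}\theta_i^2$. So $\varphi(\theta/R)^j\ge\frac12$ whenever $|\theta_i|\le k^{-1}\min\{1,Re^{m_i-W}\}$ for all $i$, which gives the lower bound.

For the upper bound, Lemma \ref{lem:gauss}(ii) shows that the event $|X_\sigma|>g$ contributes $O(e^{-cg^2})$ to $\E|X_\sigma|^2$, for some $c=c(r)>0$. Moreover $g^2\le R$, and $1-\cos t\ge t^2/3$ for $|t|\le1$. Hence
\[
1-\varphi(\theta/R)\ge\frac1{3R^2}\sum_ie^{-2m_i}\theta_i^2-O(e^{-cg^2})\qquad\text{for }|\theta|\le g.
\]
As $j\le e^{4g}$, this gives the upper bound for the integral over $|\theta|\le g$. The rest of the integral is $O(e^{-g^2/4})$, whereas the product in \eqref{eq:psi} is at least $e^{-2rg}$. The claim is proved.

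Now $M_{D+W\one}(v)+R^{-2}|X_\sigma(v)|^2=M_{D+W\one-u\ee_\sigma}(v)$, where $e^{2u}=1+e^{2W}R^{-2}$. Let $u_1$ and $u_2$ correspond to $R=e^{2T}$ and $R=e^T$. They do not depend on $D$, and they satisfy $0\le u_1\le u_2\le2g$ and $u_2-u_1\le T$. By Lemma \ref{lem:gauss}(iii) and \eqref{eq:psi},
\begin{equation}\label{eq:int}
\begin{split}
\int_{u_1}^{u_2}\partial_\sigma h_F(D+W\one-u\ee_\sigma)\,du&\ge\log\frac{\psi(e^{2T})}{\psi(e^T)}\\
&\ge T\,\#\{i:m_i\le W-2T\}-O(1).
\end{split}
\end{equation}

Next let $D$ be uniformly distributed. Fix $u\in[u_1,u_2]$ and $\tau\ne\sigma$. Then $D'=D-u\ee_\sigma+u\ee_\tau$ is also uniformly distributed. By \eqref{eq:stable}, applied twice, $F(D)=F(D-u\ee_\sigma)=F(D')$ with probability $1-O(1/d)$. In that event,
\[
\partial_\sigma h_{F(D)}(D+W\one-u\ee_\sigma)\le\partial_\sigma h_{F(D')}(D'+W\one).
\]
So the average of the integrand in \eqref{eq:int} is at most $\Av_s\partial_\sigma h_{F(D)}(D+W\one)+O(1/d)$. Averaging \eqref{eq:int} and dividing by $T$ completes the proof.
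\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rd}]
Sum Lemma \ref{lem:growth} over $\sigma$ and integrate over $W\in[0,2g]$. Since $h_F(D)\ge0$, we get
\[
\frac1d\Av_sh_{F(D)}(D+2g\one)\ge\Av_s\big(2gk-m(D)\big)-o(g).
\]
Together with both parts of Lemma \ref{lem:upper}, this gives
\[
g/2\le(2s-g)\Av_sk+o(g)\le4\varepsilon rg+o(g)=g/4+o(g),
\]
a contradiction.
\end{proof}

\section{Ideals generated by inner products}\label{sec:ideals}

In the remaining sections we work with a sequence of totally real fields with $d\to\infty$. A finite set $S$ depending on the field is called \textit{small} if $|S|\le e^{o(d)}$, and \textit{large} if $|S|\ge e^{\eta d}$ eventually, for some fixed $\eta>0$. A set that is not small is large along a subsequence. The lattices in this section need not be universal.

\begin{prop}\label{prop:ideals}
Fix $r$ and $H>0$. Let $L$ be an $\OO$-lattice of rank at most $r$, and let $V\subseteq L$ be a large set of pairwise linearly independent vectors with $\N(Q(v))\le e^{Hd}$. Then the set of ideals $B(v,w)\OO$, for distinct $v,w\in V$, is not small.
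\end{prop}

\begin{proof}
Suppose that it is small. This remains true on passing to a subsequence or to a large subset of $V$.

\medskip\noindent\textbf{Step 1: Choice of a variety.}
Consider the subspaces $F\subseteq KL$ that contain a large subset of $V$ along some subsequence. Choose them of the least possible dimension, pass to that subsequence, and replace $V$ by $V\cap F$. Then proper subspaces of $F$ contain at most $e^{o(d)}$ elements of $V$, uniformly.

Regard $V$ as a subset of $\mathbb P(F\otimes\overline K)$. Let $m$ be least such that, along some further subsequence, a large subset $S\subseteq V$ lies on an irreducible projective variety $X$ of dimension $m$ and degree at most a fixed integer $q$. Pass to that subsequence, and let $|S|\ge e^{\eta d}$. Clearly $m\ge1$. By B\'ezout's theorem and the choice of $m$,
\begin{equation}\label{eq:generic}
\text{a form of bounded degree vanishing on a large subset of $S$ vanishes on $X$.}
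\end{equation}

\noindent\textbf{Step 2: Choice of parameters.}
For $v,w\in V$ with $B(v,w)\ne0$, put
\[
c_\sigma(v,w)=\frac{B(v,w)_\sigma}{|v_\sigma||w_\sigma|},\qquad \ell_\sigma(v,w)=-\log|c_\sigma(v,w)|\ge0.
\]
Put $\ell_\sigma(v,w)=0$ if $B(v,w)=0$. Since $B(v,w)\in\OO$, we have
\begin{equation}\label{eq:ell}
\sum_\sigma\ell_\sigma(v,w)\le Hd.
\end{equation}
Let $\ell=\ell_\sigma(v,w)$, where $\sigma$, $v\in S$ and $w\in V$ are independent and uniformly distributed. After passing to a subsequence, $\E[\ell\,1_{\ell\le T}]$ converges for each positive integer $T$. The limits are nondecreasing in $T$ and at most $H$. Put $\varepsilon=\eta/(48qmr)$. Then there is an integer $T_1\ge1$ such that, for every fixed integer $T_2>T_1$, eventually
\begin{equation}\label{eq:medium}
\E[\ell\,1_{T_1<\ell\le T_2}]\le\varepsilon.
\end{equation}
Fix a multiple $n$ of $2qm$ so large that
\begin{equation}\label{eq:n}
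\varepsilon n>m(2H+\log n+T_1).
\end{equation}
Then fix $T_2>T_1$ so large that, eventually,
\begin{equation}\label{eq:T2}
\sum_{0\le i\le nHd/T_2}\binom{nd}{i}\binom{\lfloor nHd\rfloor}{i}\le e^{\eta d/4}.
\end{equation}
Let $\ell'_\sigma(v,w)$ equal $\ell_\sigma(v,w)$ if this lies in $(T_1,T_2]$, and $0$ otherwise. Let $\ell''_\sigma(v,w)$ equal $\lfloor\ell_\sigma(v,w)\rfloor$ if $\ell_\sigma(v,w)>T_2$, and $0$ otherwise. Then $\ell_\sigma\le T_1+\ell'_\sigma+\ell''_\sigma$.

\medskip\noindent\textbf{Step 3: Choice of hyperplanes and points.}
Choose $w_1,\dots,w_n\in V$ and $v\in S$ independently and uniformly. For any point $z\in\mathbb P(F\otimes\overline K)$, the vectors $w\in F$ with $B(z,w)=0$ form a proper subspace, which contains $w_j$ with probability $o(1)$. An intersection of $X$ with hyperplanes has at most $q$ components. Apply the last observation to one point on each component, adding one hyperplane at a time. It follows that, with probability $1-o(1)$,
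\begin{equation}\label{eq:position}
\text{no $m+1$ of the linear forms $B(\cdot,w_j)$ have a common zero on $X$.}
\end{equation}
By \eqref{eq:medium} and Markov's inequality, we can therefore fix $w_1,\dots,w_n$ satisfying \eqref{eq:position} such that at least a third of the $v\in S$ satisfy
\begin{equation}\label{eq:good}
v\ne w_j\ \text{ and }\ B(v,w_j)\ne0\ \text{ for all }j,\qquad\sum_{\sigma,j}\ell'_\sigma(v,w_j)\le2\varepsilon nd.
\end{equation}
Put $\rho=e^{-\eta d/(4r)}$. Sort these vectors $v$ according to the following data:
\begin{enumerate}
\item[(a)] the ideals $B(v,w_j)\OO$ for $1\le j\le n$;
\item[(b)] the array $(\ell''_\sigma(v,w_j))_{\sigma,j}$;
\item[(c)] a place $\tau$ with $\sum_j\ell_\tau(v,w_j)\le nH$, which exists by \eqref{eq:ell};
\item[(d)] the part containing $v_\tau/|v_\tau|$ in a fixed partition of the unit sphere into $O(\rho^{-r})$ parts of diameter at most $\rho$.
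\end{enumerate}
By our assumption there are $e^{o(d)}$ possibilities for (a). The array in (b) has sum at most $nHd$ and at most $nHd/T_2$ nonzero entries, so by \eqref{eq:T2} there are at most $e^{\eta d/4}$ possibilities for it. There are $O(de^{\eta d/4})$ possibilities for (c) and (d). Hence all the data are constant on a large subset $S'$.

\medskip\noindent\textbf{Step 4: A nonzero determinant.}
Let $I$ run over the $b=\binom nm$ subsets of $\{1,\dots,n\}$ of size $m$, and put $P_I=\prod_{j\notin I}B(\cdot,w_j)$. As $\dim X=m$, the forms $B(\cdot,w_j)$ with $j\in I$ have a common zero on $X$. At this point $P_I\ne0$ by \eqref{eq:position}, while $P_{I'}=0$ for $I'\ne I$. So the $P_I$ are linearly independent on $X$, and hence on $S'$ by \eqref{eq:generic}. Thus there are $v_1,\dots,v_b\in S'$ with $\det(P_I(v_a))\ne0$. Rescaling rows and columns, we obtain
\[
\Omega:=\det\Big(\prod_{j\in I}\frac{B(v_1,w_j)}{B(v_a,w_j)}\Big)_{a,I}\ne0.
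\]
By (a) all entries are units, so $|\N(\Omega)|\ge1$. Put
\[
Y_\sigma=\det\Big(\prod_{j\in I}c_\sigma(v_a,w_j)^{-1}\Big)_{a,I}.
\]
Then $|\Omega_\sigma|\le|Y_\sigma|\prod_a(|v_{1,\sigma}|/|v_{a,\sigma}|)^m$. Since $1\le\N(Q(v_a))\le e^{Hd}$, it follows that
\begin{equation}\label{eq:lower}
\sum_\sigma\log|Y_\sigma|\ge-bd\,mH.
\end{equation}

\noindent\textbf{Step 5: Upper bounds.}
The logarithm of the absolute value of the $(a,I)$ entry in $Y_\sigma$ is at most
\[
mT_1+\sum_{j=1}^n\ell'_\sigma(v_a,w_j)+\sum_{j\in I}\ell''_\sigma(v_1,w_j),
\]
where we used (b). The first sum depends only on the row, and the second only on the column. Expand the determinant and use $b!\le n^{mb}$, \eqref{eq:good} and \eqref{eq:ell}. This gives
\begin{equation}\label{eq:others}
\sum_{\sigma\ne\tau}\log|Y_\sigma|\le bd\,(m\log n+mT_1+2\varepsilon n+mH).
\end{equation}

At $\tau$, put $u_1=v_{1,\tau}/|v_{1,\tau}|$, and let $u_a$ be the multiple of $v_{a,\tau}$ with $\langle u_a,u_1\rangle=1$. By (d), $|u_a-u_1|=O(\rho)$. The entries in $Y_\tau$ are $|u_a|^mf_I(u_a)$, where
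\[
f_I(u)=\prod_{j\in I}\frac{|w_{j,\tau}|}{\langle u,w_{j,\tau}\rangle}.
\]
Put $p=n/(2qm)$, and let $\tilde f_I$ be the Taylor polynomial of $f_I$ at $u_1$ of degree $p-1$. By (c), $f_I(u_a)=O(1)$ and $f_I(u_a)=\tilde f_I(u_a)+O(\rho^p)$, with constants independent of $d$.

On the hyperplane $\langle u,u_1\rangle=1$, each $\tilde f_I$ is the restriction of a form of degree $p-1$. The forms of degree $p-1$ restricted to an irreducible projective variety of dimension $m$ and degree at most $q$ span a space of dimension at most $q\binom{p-1+m}{m}$ \cite{Ch}. This bounds the rank of the matrix of monomials evaluated at the $v_a$. That matrix has entries in $K$, so its rank is unchanged by $\tau$. Hence
\[
\operatorname{rank}\big(\tilde f_I(u_a)\big)_{a,I}\le qp^m\le\tfrac12(n/m)^m\le b/2.
\]
Expanding $Y_\tau$ by multilinearity, every nonzero term has at least $b/2$ columns of size $O(\rho^p)$. Thus
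\begin{equation}\label{eq:tau}
\log|Y_\tau|\le\tfrac12bp\log\rho+O(1)=-3\varepsilon n\,bd+O(1).
\end{equation}
Combining \eqref{eq:lower}, \eqref{eq:others} and \eqref{eq:tau}, we get $\varepsilon n\le m(2H+\log n+T_1)+o(1)$. This contradicts \eqref{eq:n}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For $x\ge0$, let $G(x)$ be the set of nonzero principal ideals of $\OO$ of norm at most $x^d$.

\begin{lem}\label{lem:lines}
Suppose that $K$ has units of all signatures, $L$ is universal, and $G(x)$ is large for a fixed $x$. Then $L$ contains a large set of pairwise linearly independent vectors $v$ with $\N(Q(v))\le x^d$.
\end{lem}

\begin{proof}
Each $\mathfrak a\in G(x)$ has a totally positive generator, so $\mathfrak a=Q(v_{\mathfrak a})\OO$ for some $v_{\mathfrak a}\in L$. Let $\nu$ be the number of lines $Kv_{\mathfrak a}$. If $Kv_{\mathfrak a}=Kv_{\mathfrak b}$, then $\mathfrak{ab}$ is the square of $B(v_{\mathfrak a},v_{\mathfrak b})\OO\in G(x)$. So every subset of $G(x)$ has a part of relative size at least $1/\nu$ which is mapped injectively into $G(x)$ by $\mathfrak a\mapsto(\mathfrak{ab})^{1/2}$, for a fixed $\mathfrak b$.

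Apply this $i\ge2$ times, each time to the preceding image. We find at least $|G(x)|/\nu^i$ ideals in $G(x)$ whose quotients are $2^i$-th powers of fractional ideals. They have the form $\mathfrak c\,\mathfrak x^{2^i}$, with $\mathfrak c$ and $\mathfrak x$ integral and $\mathfrak c$ fixed. At most $Y^i\zeta_K(i)\le Y^i\zeta(i)^d$ integral ideals have norm at most $Y$. Hence
\[
|G(x)|\le\nu^i\big(x^{i/2^i}\zeta(i)\big)^d.
\]
The expression in parentheses tends to $1$ as $i\to\infty$. Fixing $i$ sufficiently large shows that $\nu$ grows exponentially in $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there is an infinite sequence of distinct such fields. By Corollary \ref{cor:fixed} and Hermite's theorem, $d\to\infty$. By Proposition \ref{prop:rd}, we may assume $g\le g_1$.

Put $t=2Ae^{2g_1}$. By Lemma \ref{lem:box}, the box $(t,2t)^d$ contains at least $2^d$ integers. If $\alpha\ne\beta$ are two of them, then $0<|\N(\alpha-\beta)|<\N(\beta)$, so $\beta\nmid\alpha$. Hence $G(2t)$ is large, and
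\[
x_0=\inf\{x:\ G(x)\text{ is not small}\}
\]
satisfies $1\le x_0<\infty$. Choose $x>x_0$ with $x^2-1<x_0^2$. Then $G(\sqrt{x^2-1})$ is small, while $G(x)$ is large along a subsequence. Along that subsequence, let $V$ be the set given by Lemma \ref{lem:lines}. For distinct $v,w\in V$, Lemma \ref{lem:basic}(i) shows that $B(v,w)\OO$ is zero or belongs to $G(\sqrt{x^2-1})$. This contradicts Proposition \ref{prop:ideals}.
\end{proof}

\section{Proof of Theorems \ref{thm:diag} and \ref{thm:indec}}\label{sec:diag}

The arguments of \cite{Si} and \cite[Section 3]{KKOY} start from a single element of minimal trace, and the latter obtains new indecomposables of the shape $x^2\pm x+1$. We start instead from the least weighted trace at which exponentially many elements occur, and use the form $x^2-xy+y^2$.

A \textit{weight} is a vector $t\in\R_{>0}^d$ with $\prod_\sigma t_\sigma=1$. Put
\[
|\alpha|_t=\frac1d\sum_\sigma t_\sigma|\alpha_\sigma|,\qquad P_t(\lambda)=\{\alpha\in\OO^+:\ |\alpha|_t\le\lambda\}.
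\]
Every nonzero integer has $|\alpha|_t\ge1$, and $|\cdot|_t$ is additive on $\OO^+$. So an element of $P_t(\lambda)$ is a sum of at most $\lambda$ indecomposables, all in $P_t(\lambda)$. A half-open unit cube contains at most one point $(t_\sigma\alpha_\sigma)_\sigma$ with $\alpha\in\OO$, so $\max_t|P_t(\lambda)|$ is finite.

\begin{lem}\label{lem:squares}
Fix $\lambda\ge1$, $\eta>0$ and an integer $n$ with $\eta(n-1)>2\log(5\lambda n^2)$. There is no sequence of totally real fields with $d\to\infty$, weights $t$, totally positive elements $a,a_1,\dots,a_n$, polynomials
\[
q_j(x)=a(x^2-xy_j+y_j^2)-\beta_j\in K[x]\qquad(1\le j\le n),
\]
and sets $S\subseteq K$ with $|S|\ge e^{\eta d-o(d)}$, such that
\begin{enumerate}
\item[\rm(i)] the $y_j$ are distinct, $ay_j^2\in P_t(\lambda)$, $\beta_j\in\OO^+\cup\{0\}$, and no $q_j$ has a double root;
\item[\rm(ii)] $ax^2\in P_t(\lambda)$ and $q_j(x)\in\OO^+\cap a_jK^{\times2}$ for all $x\in S$ and all $j$.
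\end{enumerate}
\end{lem}

\begin{proof}
Suppose that such a sequence exists. Implied constants may depend on $\lambda$ and $n$. Write $X_\sigma=\sqrt{t_\sigma a_\sigma}\,x_\sigma$ and $Y_{j,\sigma}=\sqrt{t_\sigma a_\sigma}\,y_{j,\sigma}$. For $x\in S$,
\[
0<t_\sigma q_j(x)_\sigma=X_\sigma^2-X_\sigma Y_{j,\sigma}+Y_{j,\sigma}^2-t_\sigma\beta_{j,\sigma}\le2(X_\sigma^2+Y_{j,\sigma}^2).
\]
As $\sigma$ varies, these numbers have sum at most $4\lambda d$ and product at least $1$. Hence $\sum_\sigma|\log(t_\sigma q_j(x)_\sigma)|=O(d)$. So for each $x\in S$ there is a place $\tau$ at which $X_\tau$, all $Y_{j,\tau}$ and all $\log(t_\tau q_j(x)_\tau)$ are $O(1)$. On a large subset $S'$, the place $\tau$ is the same and $X_\tau$ lies in one interval of length $\rho=e^{-\eta d/2}$.

Write $t_\tau q_j(x)_\tau=R_j(X_\tau)$. The $R_j$ are distinct monic squarefree real quadratic polynomials with bounded coefficients, and $R_j\gg1$ on the interval. The functions $\sqrt{R_j}$ are linearly independent over $\R(X)$. A nontrivial real linear combination of them has at most $2^n$ zeros in the interval, because its norm to $\R(X)$ is a nonzero polynomial of degree at most $2^n$. Hence there are $x_1,\dots,x_n\in S'$ with
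\[
0<\Big|\det\Big(\sqrt{R_j(X_{i,\tau})}\Big)_{i,j}\Big|\ll\rho^{n(n-1)/2}.
\]
The upper bound follows by taking divided differences of the rows, since the first $n$ derivatives of $\sqrt{R_j}$ are bounded on the interval.

Choose $z_{ij}\in K$, positive at $\tau$, with $a_jz_{ij}^2=q_j(x_i)$. Put $\Omega=a_1\cdots a_n\det(z_{ij})^2$. It is nonzero, and it is the square of a determinant of algebraic integers, so $\Omega\in\OO^+$. We have $t_\tau^n\Omega_\tau\ll\rho^{n(n-1)}$. At the other places, Hadamard's inequality gives $t_\sigma^n\Omega_\sigma\le s_\sigma^n$, where
\[
s_\sigma=1+\sum_{i,j}t_\sigma q_j(x_i)_\sigma,\qquad\sum_\sigma s_\sigma\le5\lambda n^2d.
\]
Therefore
\[
1\le\N(\Omega)\ll(5\lambda n^2)^{nd}\,e^{-\eta dn(n-1)/2},
\]
which is false for large $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indec}]
An indecomposable represented by an orthogonal sum of rank one lattices is represented by one summand, and the nonzero values of a summand lie in one square class. So the second assertion follows from the first. If the first is false, there is a sequence of fields with $d\to\infty$ and $g$ bounded in which the set of square classes of indecomposables is small.

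\medskip\noindent\textbf{Step 1: A large set in one square class.}
Let $\lambda_0$ be the infimum of the $\lambda$ for which $\max_t|P_t(\lambda)|$ is not bounded by $e^{o(d)}$. By Lemma \ref{lem:box}, $1\le\lambda_0<\infty$. Choose $\lambda>\lambda_0$ and $\lambda_1$ such that
\[
\lambda e^{-\kappa}<\lambda_1<\lambda_0,\qquad\text{where }\kappa=\frac1{100\lambda^2}.
\]
Then $P_{t'}(\lambda_1)$ is small, uniformly in the weight $t'$. After passing to a subsequence, $P_t(\lambda)$ is large for some weight $t$. Hence it contains a large set of indecomposables, and so a large subset of one square class $aK^{\times2}$. Put
\[
S=\{x\in K:\ ax^2\in P_t(\lambda)\}.
\]
Then $S=-S$, and $|S|\ge e^{\eta d}$ for some fixed $\eta>0$. For $x,y\in S$, the element $axy$ is an integer because its square is. So
\[
\alpha(x,y):=a(x^2-xy+y^2)\in\OO^+.
\]

\noindent\textbf{Step 2: A change of weight.}
Let $p_\sigma$ be the average of $t_\sigma(ax^2)_\sigma$ over $x\in S$. For $y\in S$, put $f_\sigma=p_\sigma+t_\sigma(ay^2)_\sigma$, and let $\Gamma(y)$ be the geometric mean of the $f_\sigma$. Their arithmetic mean is at most $2\lambda$.

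Suppose $\Gamma(y)\ge2\lambda e^{-\kappa}$, and put $u_\sigma=f_\sigma/(2\lambda)$. The mean of $(\sqrt{u_\sigma}-1)^2$ is at most $2-2e^{-\kappa/2}\le\kappa$, and the mean of $(\sqrt{u_\sigma}+1)^2$ is at most $4$. By the Cauchy--Schwarz inequality, the mean of $|f_\sigma-2\lambda|$ is at most $4\lambda\sqrt\kappa=2/5$. Two such elements $y,y'$ thus satisfy $|ay^2-ay'^2|_t\le4/5$, which forces $y'=\pm y$.

Also, the $y\in S$ with $ay^2/4\in\OO$ form a small set, since then $ay^2/4\in P_t(\lambda_1)$. Hence
\[
S_0=\{y\in S:\ \Gamma(y)<2\lambda e^{-\kappa},\ ay^2/4\notin\OO\}
\]
is large. For $y\in S_0$ define the weight $t(y)$ by $t(y)_\sigma=t_\sigma\Gamma(y)/f_\sigma$. Since $S=-S$, the average of $|\alpha(x,y)|_{t(y)}$ over $x\in S$ is exactly $\Gamma(y)$. By Markov's inequality, the set
\[
S_y=\{x\in S:\ |\alpha(x,y)|_{t(y)}\le2\lambda_1\}
\]
has at least $c_1|S|$ elements, where $c_1=1-\lambda e^{-\kappa}/\lambda_1>0$.

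\medskip\noindent\textbf{Step 3: Decomposition into indecomposables.}
For $x\in S_y$, write $\alpha(x,y)$ as a sum of indecomposables. There are at most $2\lambda_1$ summands, and all but at most one lie in the small set $P_{t(y)}(\lambda_1)$. So $\alpha(x,y)-\beta$ is indecomposable for some $\beta$ in a small subset of $\OO^+\cup\{0\}$ that depends only on $y$.

Fix $n$ as in Lemma \ref{lem:squares}. By convexity, the average of $|S_{y_1}\cap\dots\cap S_{y_n}|$ over $S_0^n$ is at least $c_1^n|S|$. Tuples with a repeated entry have proportion $o(1)$, so there are distinct $y_1,\dots,y_n\in S_0$ for which the intersection has at least $\frac12c_1^n|S|$ elements. Sort its elements $x$ according to the $\beta_j$ chosen for $\alpha(x,y_j)$ and the square classes of the indecomposables $\alpha(x,y_j)-\beta_j$. These data are constant on a subset of size at least $e^{\eta d-o(d)}$.

Finally, $q_j(x)=\alpha(x,y_j)-\beta_j$ has no double root. Otherwise $\beta_j=3ay_j^2/4$, and $ay_j^2/4=ay_j^2-\beta_j$ would be an integer. All conditions of Lemma \ref{lem:squares} now hold, a contradiction.
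\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diag}]
We may assume $d\ge d_1$. By Proposition \ref{prop:rd}, the root discriminant of $K$ is at most $\delta=e^{2g_1}$, which depends only on $r$. As noted above, the indecomposables meet at most $r$ square classes. By Theorem \ref{thm:indec}, either $d<d_0$ or $e^{cd}\le r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} V. Blomer and V. Kala, \emph{Number fields without $n$-ary universal quadratic forms}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015), 239--252.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{CKR} W. K. Chan, M.-H. Kim and S. Raghavan, \emph{Ternary universal integral quadratic forms over real quadratic fields}, Japan. J. Math. \textbf{22} (1996), 263--273.

\bibitem{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

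\bibitem{GS} G. van der Geer and R. Schoof, \emph{Effectivity of Arakelov divisors and the theta divisor of a number field}, Selecta Math. (N.S.) \textbf{6} (2000), 377--398.

\bibitem{He} Z. He, \emph{On classic $n$-universal quadratic forms over dyadic local fields}, arXiv preprint, 2022.

\bibitem{HKK} J. S. Hsia, Y. Kitaoka and M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. \textbf{301} (1978), 132--141.

\bibitem{Ka} V. Kala, \emph{Universal quadratic forms and indecomposables in number fields: a survey}, arXiv:2301.13222.

\bibitem{KKOY} V. Kala, S. D. Kominers, M. Oller and P. Yatsyna, \emph{Kitaoka's Conjecture on universal quadratic forms is true}, arXiv:2611.37744.

\bibitem{KY} V. Kala and P. Yatsyna, \emph{On Kitaoka's conjecture and lifting problem for universal quadratic forms}, Bull. Lond. Math. Soc. \textbf{55} (2023), 854--864.

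\bibitem{KYZ} V. Kala, P. Yatsyna and B. \.Zmija, \emph{Real quadratic fields with a universal quadratic form of given rank have density zero}, arXiv:2302.12080.

\bibitem{Kim} B. M. Kim, \emph{Universal octonary diagonal forms over some real quadratic fields}, Comment. Math. Helv. \textbf{75} (2000), 410--414.

\bibitem{LRS} D. G. Larman, C. A. Rogers and J. J. Seidel, \emph{On two-distance sets in Euclidean space}, Bull. London Math. Soc. \textbf{9} (1977), 261--267.

\bibitem{Ma} J. Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. \textbf{44} (1978), 65--73.

\bibitem{Ol} M. Oller, \emph{Lower bounds on ranks of universal quadratic forms through geometry-of-numbers}, arXiv:2611.17965.

\bibitem{RS1} O. Regev and N. Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. \textbf{31} (2017), 749--757.

\bibitem{RS2} O. Regev and N. Stephens-Davidowitz, \emph{A simple proof of a reverse Minkowski theorem for integral lattices}, arXiv preprint, 2023.

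\bibitem{Si} C. L. Siegel, \emph{Sums of $m$th powers of algebraic integers}, Ann. of Math. (2) \textbf{46} (1945), 313--339.

\bibitem{Ya1} P. Yatsyna, \emph{A lower bound for the rank of a universal quadratic form with integer coefficients in a totally real number field}, Comment. Math. Helv. \textbf{94} (2019), 221--239.

\bibitem{Ya2} P. Yatsyna, \emph{Universal quadratic forms have unbounded rank in every degree}, arXiv:2611.39917.

\end{thebibliography}
\end{document}
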